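\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\TB}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\lf}{\mathfrak{l}}
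\newcommand{\pf}{\mathfrak{p}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\yb}{\mathbf{y}}
\newcommand{\zb}{\mathbf{z}}
\newcommand{\ex}{\mathbf{ex}}
\newcommand{\fr}{\mathbf{fr}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Cluster structures for periodic Belavin--Drinfeld data]
{Generalized cluster structures on Poisson--Lie groups with periodic Belavin--Drinfeld data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gekhtman, Shapiro and Vainshtein conjectured that each Belavin--Drinfeld Poisson bracket on a simply connected simple complex group $G$ is compatible with a generalized cluster structure whose upper cluster algebra is $\CC[G]$. We prove this for all Belavin--Drinfeld Poisson--Lie brackets on the groups of types $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ and $G_2$, with generalized cluster structures taken in the sense of Chekhov and Shapiro. Every nonstandard Poisson--Lie bracket on these groups is periodic, and so lies outside the known constructions for them. More generally, we treat every simple $G$ and every pair consisting of a Belavin--Drinfeld triple and its conjugate by the longest element of the Weyl group. No frozen variable is inverted. The proof adapts the method of Poisson-prime elements of Goodearl and Yakimov to algebras with nonconstant torus-invariant Casimirs.
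\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cluster algebras and Poisson--Lie groups}
Let $G$ be a connected, simply connected, simple complex algebraic group. Belavin and Drinfeld \cite{BD} classified the factorizable classical $r$-matrices of its Lie algebra. The discrete part of their data is a \emph{Belavin--Drinfeld triple} $\Ga=(\Ga_1,\Ga_2,\ga)$, that is, a nilpotent isometry $\ga\colon\Ga_1\to\Ga_2$ between two sets of simple roots. One $r$-matrix defines a Poisson--Lie bracket on $G$, and a pair of them defines a Poisson homogeneous bracket. The case $\Ga_1=\varnothing$ is called \emph{standard}.

The standard bracket is compatible with the cluster structure of Berenstein, Fomin and Zelevinsky \cite{BFZ}. Gekhtman, Shapiro and Vainshtein \cite{GSV1} proposed that each of the other Poisson--Lie brackets has a cluster structure of its own. They later found that exchange relations with more than two terms appear \cite{GSV3}. The conjecture now reads as follows \cite{GSV5,GSV6,GV}.

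\begin{conjecture*}
For each bracket on $G$ defined by a pair of Belavin--Drinfeld $r$-matrices, there is a compatible generalized cluster structure whose cluster variables are regular functions and whose upper cluster algebra is $\CC[G]$.
\end{conjecture*}

Let $\iota=-w_0$, where $w_0$ is the longest element of the Weyl group. A pair of triples $(\Ga,\bar\Ga)$ is \emph{aperiodic} if the partially defined map $\iota\bar\ga^{-1}\iota\ga$ on simple roots has no periodic orbit, and \emph{periodic} otherwise. Most known cases of the conjecture are aperiodic. They are the standard class for all $G$ \cite{BFZ,GSV1,QY}, the aperiodic pairs for $SL_n$ \cite{GSV4,GSV5}, and, by recent work of Eisner and Stella \cite{ES}, the aperiodic pairs for $Sp_{2n}$.

The opposite extreme is the pair $(\Ga,\Ga^{w_0})$, where
\[
\Ga^{w_0}:=(\iota\Ga_1,\iota\Ga_2,\iota\ga\iota).
\]
Here every root in $\Ga_1$ is periodic. A conjectural construction for one such pair on $SL_6$ was sketched in \cite{GSV3}. The case in which $\Ga$ is the Cremmer--Gervais triple of $SL_n$ was settled in \cite{GSV6}.

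If $w_0=-1$, then $\Ga^{w_0}=\Ga$. So for these groups \emph{every} nonstandard Poisson--Lie bracket is of this extreme kind. To our knowledge, the conjecture was not known for any of them.

\subsection{Overview of results}
We use the generalized cluster algebras of Chekhov and Shapiro \cite{CS}, with normalized coefficients that are monomials in the frozen variables. The definition is recalled in \S\ref{seeds}.

\begin{maintheorem*}
For every connected, simply connected, simple complex group $G$ and every Belavin--Drinfeld triple $\Ga$, the ring $\CC[G]$ is a generalized upper cluster algebra, with no frozen variable inverted, which is compatible with all brackets associated to the pair $(\Ga,\Ga^{w_0})$. All cluster variables are prime elements of $\CC[G]$.
\end{maintheorem*}

\begin{corollary*}
The conjecture holds for all Belavin--Drinfeld Poisson--Lie brackets on the simply connected groups of types $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ and $G_2$.
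\end{corollary*}

Theorem \ref{main} gives the full statement. Each seed has one exchange relation of degree $n$ for each component of $\Ga_1$ of type $A_{n-1}$, and all its other exchange relations are binomial.

The papers \cite{GSV2,GSV6} use a narrower rule for the exponents of frozen variables in nonbinomial relations, a rule which is relaxed in \cite{GSV7}. Our seeds always obey it in types $A$ and $C$. In the other types they obey it under a condition on the Dynkin diagram, and in general we use the wider definition; see Remark \ref{convention}. We make no claim about pairs other than $(\Ga,\Ga^{w_0})$, or about equality of the cluster algebra with the upper cluster algebra.

\subsection{Poisson-prime elements and proof of the Main Theorem}
Our method comes from the work of Goodearl and Yakimov \cite{GY} on Poisson nilpotent algebras. There a cluster is a sequence of prime elements, each Poisson-normal in one member of a chain of Poisson subalgebras. The exchange relations are forced by Poisson-normality and unique factorization. The exchange matrix is the solution of a linear system, and this solution is unique because all torus-invariant Casimirs are constant.

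In our setting there are $|\Ga_1|$ independent torus-invariant Casimirs. We confine them to one part of the cluster and apply the reasoning of \cite{GY} to the rest.

\begin{step}
In Section \ref{charts} we show how a log-canonical system of prime elements with a suitable volume form determines its own exchange polynomials and their mutations. Related arguments appear in \cite{GLS} for factoriality, in \cite{GHK} for volume forms, and in \cite{LP} for mutation by substitution.
\end{step}

\begin{step}
Let $K_\pm$ be the standard maximal unipotent subgroups of the Levi subgroup attached to $\Ga_2$. In Section \ref{chartG} we construct coordinates on $G$ of two kinds. The first kind is a triangular sequence of minors on $K_+\backslash G/K_-$. The second is pulled back from a product of groups $GL_n$ by a \emph{monodromy map}, which compares two Gauss decompositions.
\end{step}

\begin{step}
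In Section \ref{brackets} we prove that these coordinates are log-canonical. Up to log-canonical terms, the two kinds Poisson-commute, and the second kind carries the bracket of the Poisson dual of $GL_n$. The cluster structure on that dual \cite{GSV2,GV} is the one substantial result that we quote.
\end{step}

\begin{step}
In Section \ref{mainsec} we determine the shape of the exchange polynomials from a linear system, and assemble them into a seed.
\end{step}

The use of a map to the Poisson dual of a smaller general linear group is due to \cite{GSV6}, in the Cremmer--Gervais case. That paper predicts such maps for other periodic data on $SL_n$ and asks what the complementary Poisson space should be. For the pairs $(\Ga,\Ga^{w_0})$, in every Lie type, our answer is $K_+\backslash G/K_-$.

\subsection{Notation and conventions}
The base field is $\CC$. We write $\doteq$ for equality up to a nonzero constant, $[a]_+:=\max(a,0)$, and $Z(f)$ for the zero set of $f$. The standard basis of $\ZZ^N$ is $\ep_1,\dots,\ep_N$. For a tuple $\xb=(x_1,\dots,x_N)$, put $\xb^m:=\prod x_i^{m_i}$ and $\dlog\xb:=\bigwedge dx_i/x_i$.

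A tuple $\xb$ in a Poisson algebra is \emph{log-canonical} if $\{\xb^m,\xb^{m'}\}=\Omega(m,m')\,\xb^{m+m'}$ for a skew-symmetric bilinear form $\Omega$ on $\CC^N$. An element is \emph{Poisson-normal} if it generates a Poisson ideal.

\section{Generalized cluster algebras and prime charts}
\label{charts}

\subsection{Generalized seeds}
\label{seeds}
Fix a partition $[1,N]=\ex\sqcup\fr$ into exchangeable and frozen indices. A \emph{generalized seed} $\Sigma$ in a field of rational functions in $N$ variables consists of
\begin{enumerate}
\item[(i)] a free generating set $\xb=(x_1,\dots,x_N)$, the \emph{extended cluster};
\item[(ii)] a skew-symmetrizable integer matrix $(\beta_{jk})_{j,k\in\ex}$;
\item[(iii)] for each $k\in\ex$, a \emph{degree} $d_k\ge1$ and monomials $p_{k,0},\dots,p_{k,d_k}$ in the frozen variables which have no common factor.
\end{enumerate}
Its \emph{exchange polynomials} are
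\begin{equation}
\label{Pk}
P_k=\sum_{s=0}^{d_k}p_{k,s}\prod_{j\in\ex}x_j^{\,s[\beta_{jk}]_++(d_k-s)[-\beta_{jk}]_+}.
\end{equation}
No variable divides $P_k$.

The mutation $\mu_k$ keeps the degrees and replaces $x_k$ by $x_k':=P_k/x_k$. It changes the signs of row and column $k$ of $\beta$, and for $i,j\ne k$ it sets
\[
\beta'_{ij}=\beta_{ij}+d_k\bigl([\beta_{ik}]_+[\beta_{kj}]_+-[-\beta_{ik}]_+[-\beta_{kj}]_+\bigr).
\]
This is ordinary mutation of the matrix $(\beta_{ij}d_j)$. Finally, $p'_{k,s}=p_{k,d_k-s}$. For $j\neq k$, the tuple $(p'_{j,s})_s$ is the unique tuple of monomials without common factor that is proportional to
\[
\Bigl(p_{j,s}\;p_{k,d_k}^{\,s[\beta_{kj}]_+}\;p_{k,0}^{\,-s[-\beta_{kj}]_+}\Bigr)_s .
\]

The \emph{upper cluster algebra} $\UU(\Sigma)$ is the intersection of the rings
\[
\CC[x_k^{\pm1}\ (k\in\ex),\ x_j\ (j\in\fr)]
\]
over all seeds mutation-equivalent to $\Sigma$. A Poisson bracket is \emph{compatible} if the extended clusters of all these seeds are log-canonical.

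\subsection{Prime charts}

\begin{lemma}
\label{rank}
Let $x_1,\dots,x_N$ be regular functions on a smooth variety of dimension $N$, and $E$ a prime divisor along which $x_k$ has a simple zero. If $dx_1\wedge\dots\wedge dx_N$ vanishes along $E$ to order $e\in\{0,1\}$, then the restrictions to $E$ of the $x_i$, $i\ne k$, have transcendence degree $N-1-e$.
\end{lemma}

\begin{proof}
The determinant of a matrix of corank $c$ along $E$ vanishes to order at least $c$. So the Jacobian matrix has corank $e$ at a general point of $E$. Its kernel lies in $\ker dx_k$, which is the tangent space of $E$.
\end{proof}

For the rest of this section, $X$ is a smooth affine Poisson variety of dimension $N$ with a nowhere vanishing $N$-form $\nu$. We assume that $\OO:=\CC[X]$ is a unique factorization domain whose units are constant.

\begin{definition}
A \emph{prime chart} on $X$ is a log-canonical tuple $\xb$ of $N$ prime elements of $\OO$, with a partition $[1,N]=\ex\sqcup\fr$, such that
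\[
\OO[x_1^{-1},\dots,x_N^{-1}]=\CC[x_1^{\pm1},\dots,x_N^{\pm1}]
\qquad\text{and}\qquad
\nu\doteq\Bigl(\prod_{j\in\fr}x_j\Bigr)\dlog\xb .
\]
For $k\in[1,N]$ we then put
\[
\TT_k:=\CC[x_i^{\pm1}\mid i\ne k],\qquad
\OO_k:=\OO[x_i^{-1}\mid i\ne k],\qquad
\pf_k:=\TT_k\cap x_k\OO_k .
\]
\end{definition}

Thus $\pf_k$ is the prime ideal of relations among the other variables on $Z(x_k)$.

The derivations $\partial_j:=x_j^{-1}\{x_j,-\}$ act diagonally on Laurent monomials. If such a derivation preserves a principal ideal $(P)$ of a Laurent polynomial ring, then $P$ is an eigenvector, because the Newton polytope of $\partial_jP$ lies in that of $P$.

\begin{proposition}
\label{local}
Let $\xb$ be a prime chart.

{\rm(a)} If $k\in\fr$, then $\pf_k=0$ and $\OO_k=\TT_k[x_k]$.

{\rm(b)} If $k\in\ex$, then $\pf_k=(P)$ for an irreducible $P\in\TT_k$. Moreover,
\[
\OO_k\cong\TT_k[u,v]/(uv-P),\qquad u\leftrightarrow x_k,\quad v\leftrightarrow x_k':=P/x_k .
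\]

{\rm(c)} In {\rm(b)}, $P$ is an eigenvector of $\partial_j$ for all $j\ne k$. Each of $x_k$ and $x_k'$ is Poisson-normal in $\OO_k$ if and only if $P$ is also an eigenvector of $\partial_k$.
\end{proposition}

\begin{proof}
We have $\bigwedge dx_i\doteq(\prod_{j\in\ex}x_j)\,\nu$. By Lemma \ref{rank}, $\pf_k$ has height $0$ in (a) and height $1$ in (b). Let $S:=\TT_k[x_k]$ in (a) and $S:=\TT_k[x_k,x_k']$ in (b). Then $S\subseteq\OO_k\subseteq S[x_k^{-1}]$. So $S=\OO_k$ as soon as the map $S/x_kS\to\OO_k/x_k\OO_k$ is injective. In (a) this is the statement $\pf_k=0$.

In (b), $S\cong\TT_k[u,v]/(uv-P)$, since both rings are domains of dimension $N$. Hence $S/x_kS=(\TT_k/P)[v]$ is a domain of dimension $N-1$. Choose $l$ with $\partial P/\partial x_l\notin(P)$. Differentiating $x_kx_k'=P$ gives
\[
dx_k'\wedge dx_k\wedge\bigwedge_{i\ne k,l}dx_i=\pm\frac1{x_k}\frac{\partial P}{\partial x_l}\bigwedge_i dx_i ,
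\]
which does not vanish along $Z(x_k)$. So the image of $S/x_kS$ has transcendence degree $N-1$, and the map is injective.

(c) For $j\ne k$, the derivation $\partial_j$ preserves $\TT_k$ and $x_k\OO_k$, and hence $(P)$. Next, $\{x_k,x_k'\}=\partial_kP\in\TT_k$. By (b), each of $x_k,x_k'$ is Poisson-normal exactly when it divides this element. In both cases this means $\partial_kP\in(P)$.
\end{proof}

\subsection{Mutations of prime charts}

\begin{theorem}
\label{criterion}
Let $\Sigma$ be a generalized seed whose extended cluster is a prime chart on $X$. Assume for all $k\in\ex$ that $P_k$ generates $\pf_k$ and that $x_k$ is not Poisson-normal in $\OO$. Then every seed mutation-equivalent to $\Sigma$ has the same properties, and $\OO=\UU(\Sigma)$.
\end{theorem}

\begin{proof}
Fix $k\in\ex$. Then $x_k'=P_k/x_k$ lies in $\OO$, and $x_k\nmid x_k'$ by Proposition \ref{local}(b). We claim that $x_i\nmid P_k$ in $\OO$ for $i\ne k$.

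If $i\in\fr$, this follows from Proposition \ref{local}(a). If $i\in\ex$ and $\beta_{ik}\ne0$, then $P_k$ is congruent modulo $x_i$ to a monomial in the other variables. If $i\in\ex$ and $\beta_{ik}=0$, then $P_k\in\TT_i$, and $x_i\mid P_k$ would make $P_k$ and $P_i$ associates in $\TT_i$. Then $P_k$ would be an eigenvector of $\partial_k$, and $x_k$ would be Poisson-normal, both by Proposition \ref{local}(c). This proves the claim.

By Proposition \ref{local}(b), $x_k'$ is prime in $\OO_k$, and $\OO_k[1/x_k']=\TT_k[(x_k')^{\pm1}]$. By the claim, $x_k'$ is prime in $\OO$. The new extended cluster $\xb'$ satisfies $\dlog\xb'=-\dlog\xb$. By Proposition \ref{local}(c), it is log-canonical and $x_k'$ is not Poisson-normal. So $\xb'$ is a prime chart.

It remains to see that each $P_j'$ is irreducible and vanishes on $Z(x'_j)$. If $j=k$ or $\beta_{kj}=0$, then $P_j'=P_j$. Otherwise, let $M$ be the monomial obtained from $P_k$ by setting $x_j=0$. It is the term $s=d_k$ of \eqref{Pk} if $\beta_{kj}>0$, and the term $s=0$ if $\beta_{kj}<0$. On $Z(x_j)$ we have $x_k=M/x_k'$. This substitution is an isomorphism of Laurent polynomial rings. By the formulas of \S\ref{seeds}, it carries $P_j$ to $P_j'$ times a Laurent monomial. Thus $\mu_k\Sigma$ inherits the hypotheses, and so does every seed by induction.

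Proposition \ref{local}(a), applied to all seeds, gives $\OO\subseteq\UU(\Sigma)$. Conversely, an element of $\UU(\Sigma)$ can only have poles along the divisors $Z(x_k)$, $k\in\ex$. Its Laurent expansion in the seed $\mu_k\Sigma$ shows that it has no pole along $Z(x_k)$.
\end{proof}

\section{Belavin--Drinfeld brackets}

\subsection{The brackets}
Fix a maximal torus $T\subset G$, opposite maximal unipotent subgroups $N_\pm$, and a nondegenerate invariant form $\la-,-\ra$ on $\g=\n_+\oplus\tf\oplus\n_-$. Write $\xi=\xi_>+\xi_0+\xi_<$ accordingly, and $\xi_\ge=\xi_>+\xi_0$, $\xi_\le=\xi_<+\xi_0$. We identify $\tf^*$ with $\tf$, and the simple roots $\alpha_i$ with their indices $i\in\Pi$. The fundamental weights are $\varpi_i$. Recall that $\CC[G]$ is a unique factorization domain whose units are constant. We denote the Haar form of $G$ by $\nu$.

Let $\Ga=(\Ga_1,\Ga_2,\ga)$ be a Belavin--Drinfeld triple. Nilpotency means that no nonempty subset of $\Ga_1$ is stable under $\ga$. All components of $\Ga_1$ have type $A$, since otherwise $\ga$ would fix the branch node or the multiple bond of the Dynkin diagram.

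For $a=1,2$, let $L_a$ be the standard Levi subgroup attached to $\Ga_a$ and $\g_a$ the derived algebra of $\Lie L_a$. Let $U_a^\pm\subset N_\pm$ be the unipotent radicals of the corresponding parabolic subgroups. Put
\[
K_\pm:=N_\pm\cap L_2 .
\]
The half sums of positive roots of $\g,\g_1,\g_2$ are $\rho,\rho_1,\rho_2$.

We also write $\ga$ for the isomorphism $\g_1\to\g_2$ matching the Chevalley generators, extended by zero on $\g_1^\perp$, and $\ga^*$ for its adjoint. On $\n_\pm$, the map $\ga$ is a nilpotent Lie algebra endomorphism. It integrates to a homomorphism $\ga\colon N_\pm\to K_\pm$.

The $r$-matrices of class $\Ga$ correspond to the operators
\[
R\xi=R_0\xi_0+(1-\ga)^{-1}\xi_>-\ga^*(1-\ga^*)^{-1}\xi_< ,
\]
where $R_0$ is an endomorphism of $\tf$ such that
\begin{equation}
\label{R0}
R_0+R_0^*=1,\qquad R_0(\alpha-\ga\alpha)=\alpha\quad(\alpha\in\Ga_1).
\end{equation}
See \cite[\S2.1]{GSV6}. Define the gradients of a function $f$ on $G$ by
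\[
\la\nabla f(g),\xi\ra=\tfrac{d}{ds}\big|_0 f(e^{s\xi}g),\qquad
\la\nabla' f(g),\xi\ra=\tfrac{d}{ds}\big|_0 f(ge^{s\xi}),
\]
so that $\nabla f=\Ad_g\nabla'f$. The bracket attached to a pair of operators $(R,R')$ is
\begin{equation}
\label{bracket}
\{f,f'\}=\la R'\nabla'f,\nabla'f'\ra-\la R\nabla f,\nabla f'\ra .
\end{equation}

We are interested in the case where $R'$ has class $\Ga^{w_0}$. The Tits representative $\dot w_0$ sends the Chevalley generators $e_{\pm\alpha_i}$ to $-e_{\mp\iota\alpha_i}$. Right translation by $\dot w_0^{-1}$ conjugates $R'$ by $\Ad\dot w_0$. So we may and do assume that
\[
R'\xi=R_0'\xi_0+(1-\ga)^{-1}\xi_<-\ga^*(1-\ga^*)^{-1}\xi_> ,
\]
where $R_0'$ is a second solution of \eqref{R0}.

Let $H$ be the identity component of $\{t\in T\mid t^\alpha=t^{\ga\alpha}\ \text{for all}\ \alpha\in\Ga_1\}$. It has codimension $|\Ga_1|$ in $T$. Since $\Ad H$ commutes with $R$, left multiplication by $H$ preserves the bracket.

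\subsection{Hamiltonian vector fields}
Let $\lf:=\{(R\xi,R\xi-\xi)\mid\xi\in\g\}\subset\g\oplus\g$. It is spanned by the pairs $(y,\ga y)$ with $y\in\n_+$, the pairs $(\ga^*y,y)$ with $y\in\n_-$, and $\lf_0:=\lf\cap(\tf\oplus\tf)$. By \eqref{R0},
\begin{equation}
\label{l0}
(y,\ga y)\in\lf\ \ (y\in\g_1),\qquad
\lf_0\subseteq\{(x,x')\mid\alpha(x)=(\ga\alpha)(x')\ \text{for all}\ \alpha\in\Ga_1\}.
\end{equation}
Define $\lf'$ and $\lf_0'$ from $R'$ in the same way. They have the same description, with $\n_+$ and $\n_-$ interchanged.

Let $F$ be a rational function on $G\times G$ which restricts to a function $f$ on the diagonal. Define $\g$-valued functions $\zeta,\zeta'$ on $G$ by
\begin{equation}
\label{zeta}
\begin{aligned}
\la\zeta(g),x-x'\ra&=\tfrac{d}{ds}\big|_0F(e^{sx}g,e^{sx'}g), &&(x,x')\in\lf,\\
\la\zeta'(g),x-x'\ra&=\tfrac{d}{ds}\big|_0F(ge^{sx},ge^{sx'}), &&(x,x')\in\lf'.
\end{aligned}
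\end{equation}
We call $F$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(i)] Acting on the left, $(y,\ga y)$ for $y\in\n_+$ and $(0,y)$ for $y\in\Lie U_2^-$ annihilate $F$, and $F$ is an eigenfunction of $\lf_0$.
\item[(ii)] Acting on the right, $(y,\ga y)$ for $y\in\n_-$ and $(0,y)$ for $y\in\Lie U_2^+$ annihilate $F$, and $F$ is an eigenfunction of $\lf'_0$.
\end{enumerate}

\begin{lemma}
\label{ham}
For every function $f'$ on $G$,
\[
\{f,f'\}=\la\zeta,\nabla f'\ra-\la\zeta',\nabla'f'\ra .
\]
If $F$ is admissible, then $\zeta=fh+\kappa$ and $\zeta'=fh'+\kappa'$, where $h,h'\in\tf$ are constant, $\kappa$ has values in $\Lie K_+$, and $\kappa'$ has values in $\Lie K_-$.
\end{lemma}

\begin{proof}
Let $\nabla_1F$ and $\nabla_1'F$ be the gradients of $F$ in its first argument. From $R+R^*=1$ and \eqref{zeta} we get $\zeta=\nabla_1F-R\nabla f$, and likewise $\zeta'=\nabla_1'F-R'\nabla'f$. Substitute these in \eqref{bracket}, and use $\la\nabla_1F,\nabla f'\ra=\la\nabla_1'F,\nabla'f'\ra$.

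If $F$ is admissible, then $\zeta$ is orthogonal to $(1-\ga)\n_+=\n_+$ and to $\Lie U_2^-$. So it lies in $\tf+\Lie K_+$. Its pairing with $\tf$ is the derivative of $F$ along $\lf_0$. The argument for $\zeta'$ is the same.
\end{proof}

The next lemma replaces the strong rationality theorem of \cite{GY}.

\begin{lemma}
\label{corank}
At a general point of $G$, the Hamiltonian vectors and the tangent space of the $H$-orbit span a subspace of codimension at most $|\Ga_1|$.
\end{lemma}

\begin{proof}
By semicontinuity, it is enough to find one such point. At $t\in T$, the Hamiltonian vectors form the image of the skew-symmetric operator $\Phi=R-\Ad_tR'\Ad_t^{-1}$, which preserves $\n_\pm$. Put $\mu:=\Ad_t\ga^*\Ad_t^{-1}$. On $\n_+$,
\[
\Phi=(1-\ga)^{-1}+(1-\mu)^{-1}-1=(1-\ga)^{-1}(1-\ga\mu)(1-\mu)^{-1}.
\]
For a root $\theta$ of $\g_1$, the operator $\ga\mu$ acts on the root space of $\ga\theta$ by $t^{\theta-\ga\theta}$. It kills the remaining root spaces. Nilpotency gives $\ga\theta\ne\theta$. So for general $t$ the operator $\Phi$ is invertible on $\n_+$, and by skew-symmetry also on $\n_-$. The span therefore contains $\n_+\oplus\Lie H\oplus\n_-$.
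\end{proof}

\subsection{The Poisson dual of $GL_n$}
For $V\in GL_n$, put $c_r(V):=\tr\Lambda^rV$, so that $c_0=1$ and $c_n=\det$. For $2\le i\le j\le n$, let $h_{ij}(V)$ be the minor in rows $[i,i+n-j]$ and columns $[j,n]$, and put $h_{11}:=\det$. For $k,l\ge1$ with $k+l\le n$, let $\ph_{kl}(V)$ be the determinant formed by
\begin{itemize}
\item the last $k$ columns of the identity matrix,
\item the last $l$ columns of $V$,
\item the last column of each of $V^2,\dots,V^{n-k-l+1}$.
\end{itemize}
All these functions are \emph{homogeneous}, by which we mean that they are eigenfunctions both for scalar multiplication and for conjugation by diagonal matrices.

For a function $\ph$ on $GL_n$, put $\xi(\ph):=\nabla\ph-\nabla'\ph$, with gradients taken for the trace form. The standard dual bracket \cite{GSV2,GV} is
\[
\{\ph,\ph'\}^\dagger=\la\xi(\ph)_>+\tfrac12\xi(\ph)_0,\xi(\ph')\ra+\la\xi(\ph),\nabla'\ph'\ra .
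\]
For homogeneous $\ph,\ph'$, it agrees modulo $\CC\ph\ph'$ with
\begin{equation}
\label{dagger}
\la\xi(\ph)_\ge,\nabla\ph'\ra+\la\xi(\ph)_<,\nabla'\ph'\ra .
\end{equation}

\begin{theorem}[{\cite{GSV2}, \cite[\S\S1.2--1.3]{GV}}]
\label{GLn}
Up to signs, the functions $h_{ij}$, $\ph_{kl}$ and $c_1,\dots,c_{n-1}$ form the extended cluster of a generalized seed with the following properties.

{\rm(a)} The frozen variables are the $h_{ii}$ and the $c_r$. Apart from $h_{11}$, all initial variables are irreducible in $\CC[GL_n]$. All cluster variables are regular, and $\CC[GL_n]$ is the upper cluster algebra with only $h_{11}$ inverted.

{\rm(b)} The extended cluster is log-canonical for $\{-,-\}^\dagger$.

{\rm(c)} The exchange polynomial of $\ph_{11}$ is $\sum_{r=0}^n\pm c_r\ph_{21}^r\ph_{12}^{n-r}$. The other exchange polynomials are binomials that do not involve $c_1,\dots,c_{n-1}$.
\end{theorem}

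For $n=2$, read $\ph_{21}=1$ and $\ph_{12}=h_{22}$. In this case the theorem comes down to the identity $-v_{12}v_{21}=v_{22}^2-c_1v_{22}+c_2$.

On the big cell, where all $h_{ii}\ne0$, write $V=V_+\tau V_-$ with $V_+$ upper unitriangular, $\tau=\mathrm{diag}(\tau_1,\dots,\tau_n)$ and $V_-$ lower unitriangular. Then $h_{ii}=\tau_i\cdots\tau_n$. Let $\zb$ be the list of initial variables other than the $h_{ii}$. We write $dV_\pm$ for the invariant volume forms on the unitriangular groups.

\begin{corollary}
\label{GLvol}
The functions $(\tau,\zb)$ identify the subset of the big cell on which no member of $\zb$ vanishes with $(\CC^*)^{n^2}$. Modulo the differentials $d\tau_i$,
\[
dV_+\wedge dV_-\doteq\prod_{i<j}\frac{\tau_i}{\tau_j}\cdot\prod_{r=1}^{n-1}\frac{c_r}{\tau_1\cdots\tau_r}\cdot\dlog\zb .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{GLn}(a), each extended cluster identifies an open subset of $GL_n$ with a torus. So the Haar form equals $\dlog\tau\wedge\dlog\zb$ times a Laurent monomial in the initial variables, up to a constant.

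An exchangeable variable has exponent $0$ in this monomial. Indeed, its zero set meets the adjacent torus, and mutation preserves the logarithmic form up to sign. A frozen variable other than $\det$ has exponent $1$, because inverting all the other variables turns $\CC[GL_n]$ into a polynomial ring in it over their Laurent ring. Invariance under scalars then gives $\det$ the exponent $1-n$. So the monomial is $\prod_r c_r/(\tau_1\cdots\tau_r)$.

On the other hand, the Haar form is $\prod_{i<j}(\tau_j/\tau_i)\,dV_+\wedge\dlog\tau\wedge dV_-$ up to a constant.
\end{proof}

\section{Prime coordinates on $G$}
\label{chartG}

In this section we construct the extended cluster and express the Haar form in it. The Poisson bracket is not used yet.

\subsection{A triangular sequence of minors}
Let $\De^i$ be the regular function on $G$ which takes the value $t^{\varpi_i}$ on $N_-tN_+$. For Weyl group elements $u,v$, put $\De^i_{u,v}(g):=\De^i(\dot u^{-1}g\dot v)$. These generalized minors \cite{FZ} are prime elements of $\CC[G]$ and eigenfunctions of $T\times T$. They are left invariant under $\dot uN_-\dot u^{-1}$ and right invariant under $\dot vN_+\dot v^{-1}$.

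Let $w$ be the longest element of the Weyl group of $L_2$. We call
\[
\De_i^{(1)}:=\De^{\iota i}_{w_0,w_0},\qquad \De^{(2)}_i:=\De^i_{w,w}\qquad(i\in\Pi)
\]
the \emph{corner minors}. The corner minor $\De^{(a)}_i$ is \emph{inner} if $i\in\Ga_a$, and \emph{outer} otherwise. Nonvanishing of all $\De_i^{(1)}$, respectively of all $\De_i^{(2)}$, is equivalent to the existence of a decomposition
\begin{align}
g&=n_+t_1n_-, && n_\pm\in N_\pm,\ t_1\in T,\label{gauss1}\\
g&=u_-k_+t_2k_-u_+, && u_\pm\in U_2^\pm,\ k_\pm\in K_\pm,\ t_2\in T.\label{gauss2}
\end{align}
Here $\De_i^{(1)}=t_1^{-\varpi_i}$ and $\De_i^{(2)}=t_2^{w\varpi_i}$. The value at $t_a$ of any character of $L_a$ is a Laurent monomial in the outer corner minors. Let $G^\circ$ be the open set on which both decompositions exist.

Choose a reduced word $(i_1,\dots,i_\ell)$ for $w_0$ whose first $m$ letters form a reduced word for $w$. Put $w_k:=s_{i_1}\cdots s_{i_k}$ for $k\geq1$ and $v_k:=s_{i_1}\cdots s_{i_{k-1}}$. For $m<k\le\ell$, define
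\[
y_k:=\De^{i_k}_{v_k,v_k},\qquad y_k':=\De^{i_k}_{w_k,v_k},\qquad y_k'':=\De^{i_k}_{w_k,w_k}.
\]
Then $y_k''=y_j$ if $j$ is the next position with $i_j=i_k$, and $y_k''=\De^{(1)}_{\iota i_k}$ if there is no such position. Let $\yb$ be the list of all $y_k$, $y_k'$ and $\De_i^{(1)}$.

Every $i\in\Pi$ occurs after position $m$, because $\varpi_i-w_0\varpi_i$ has full support while $\Ga_2\ne\Pi$. At its first such occurrence, $y_k=\De^{(2)}_i$. So $\yb$ contains all $2|\Pi|$ corner minors.

Put $\theta_k:=v_k\alpha_{i_k}$. Using root subgroups $X_\theta$, write the factors in \eqref{gauss1} as
\[
n_+=X_{\theta_1}(a_1)\cdots X_{\theta_\ell}(a_\ell),\qquad n_-=X_{-\theta_\ell}(b_\ell)\cdots X_{-\theta_1}(b_1).
\]
The factors with $k\le m$ parametrize $K_\pm$. The members of $\yb$ are left $K_+$-invariant and right $K_-$-invariant. So they are functions of $t_1$ and of the $a_k,b_k$ with $k>m$. Let $Y$ be the open subset of the space of these variables on which all $\De^{(2)}_i$ are nonzero. Thus $Y=K_+\backslash G^\circ/K_-$.

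\begin{lemma}
\label{Ychart}
{\rm(a)} The members of $\yb$ are algebraically independent, and inverting them in $\CC[Y]$ gives their Laurent polynomial ring.

{\rm(b)} $\dlog\yb\doteq t_1^{-\rho}\,t_2^{-w\rho}\,\dlog t_1\wedge\bigwedge_{k>m}da_k\wedge db_k$.

{\rm(c)} If $y\in\yb$ is not a corner minor, then the relations among the other members of $\yb$ on $Z(y)$ form a prime ideal of height one.
\end{lemma}

\begin{proof}
The invariance properties of the minors and a rank one computation give
\begin{equation}
\label{triang}
y_k\doteq y_k'a_k+e_k,\qquad y_k'\doteq y_k''b_k+e_k' .
\end{equation}
Here $e_k'$ is a regular function of $t_1$ and the $a_j,b_j$ with $j>k$, and $e_k$ is a regular function of these and $b_k$. By descending induction, all $a_k,b_k$ with $k>m$ are Laurent polynomials in $\yb$. Since $\yb$ has $\dim Y$ members, (a) follows.

The Jacobian matrix of \eqref{triang} is triangular. So the coefficient in (b) is $\prod_{k>m}y_k''/y_k$, which telescopes to $\prod_i\De_i^{(1)}/\De_i^{(2)}$.

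By (b), $\dlog\yb$ is regular and nowhere zero on $Y$. The members of $\yb$ are distinct primes, so (c) follows from Lemma \ref{rank}.
\end{proof}

The recursion \eqref{triang} has the same form as the one for sequences of Poisson-prime elements in \cite{GY}.

\subsection{The monodromy map}
Consider a component of $\Ga_1$ of type $A_{n-1}$, with nodes $j_1,\dots,j_{n-1}$ in their order along the diagram. The irreducible representations of $L_1$ and $L_2$ with highest weights $\varpi_{j_1}$ and $\varpi_{\ga j_1}$ have dimension $n$. Choose bases in which the Chevalley generators for $j_r$, respectively $\ga j_r$, act by the matrix units $E_{r,r+1}$ and $E_{r+1,r}$.

Let $\GG$ be the product of these groups $GL_n$ over all components. We obtain homomorphisms $\psi_a\colon L_a\to\GG$ with $\psi_2\ga=\psi_1$ on $\g_1$. We extend $\psi_1$ trivially over $U_1^+$ and over $U_1^-$. Let $\NN_\pm$ and $\TB$ be the unitriangular and diagonal subgroups of $\GG$. Then $\psi_2$ maps $K_\pm$ isomorphically onto $\NN_\pm$.

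The \emph{monodromy map} $V\colon G^\circ\to\GG$ is defined by
\begin{equation}
\label{V}
V:=A^{-1}MB^{-1},\quad A:=\psi_1(n_+),\quad B:=\psi_1(t_1n_-),\quad M:=\psi_2(k_+t_2k_-).
\end{equation}
It takes values in the big cell, with factors
\begin{gather*}
V_+=\psi_2\bigl(\ga(n_+)^{-1}k_+\bigr),\qquad \tau=\psi_2(t_2)\psi_1(t_1)^{-1},\\
V_-=\psi_1(t_1)\,\psi_2\bigl(k_-\ga(n_-)^{-1}\bigr)\,\psi_1(t_1)^{-1}.
\end{gather*}
The entries of $\tau$ are Laurent monomials in the corner minors.

\begin{lemma}
\label{product}
The projection to $Y$ and the maps $V_\pm$ give an isomorphism $G^\circ\cong Y\times\NN_+\times\NN_-$. Along the fibers over $Y$,
\[
dV_+\wedge dV_-\doteq t_1^{-2\rho_1}\bigwedge_{k\le m}da_k\wedge db_k .
\]
Right multiplication by $K_-$ changes only the coordinate $V_-$.
\end{lemma}

\begin{proof}
The fibers are free orbits of $K_+\times K_-$. Replacing $g$ by $kgk'$ replaces $\ga(n_+)^{-1}k_+$ and $k_-\ga(n_-)^{-1}$ by
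\[
\ga(n_+)^{-1}\cdot\ga(k)^{-1}k\cdot k_+\qquad\text{and}\qquad k_-\cdot k'\ga(k')^{-1}\cdot\ga(n_-)^{-1}.
\]
The map $k\mapsto\ga(k)^{-1}k$ is an automorphism of the affine space $K_+$, with inverse $z\mapsto\cdots\ga^2(z)\ga(z)z$. So its Jacobian is constant. The same holds for $k'\mapsto k'\ga(k')^{-1}$. Translations preserve the volume forms, and conjugation by $\psi_1(t_1)$ contributes $t_1^{-2\rho_1}$.
\end{proof}

Let $i=j_r\in\Ga_1$, and evaluate $c_r$ and $\tau_1,\dots,\tau_r$ on the factor of $\GG$ that belongs to the component of $i$. Put
\begin{equation}
\label{fi}
f_i:=\frac{c_r(V)}{\tau_1\cdots\tau_r}\;t_1^{-\varpi_i}\,t_2^{\varpi_{\ga i}} .
\end{equation}

\begin{lemma}
\label{fregular}
The function $f_i$ is regular on $G$. Both $f_i/c_r(V)$ and $c_n(V)$ are Laurent monomials in the outer corner minors.
\end{lemma}

\begin{proof}
Let $m_1\in L_1$ and $m_2\in L_2$ be defined by $g\in U_1^+m_1U_1^-$ and $g\in U_2^-m_2U_2^+$. Then $V$ is conjugate to $\psi_2(m_2)\psi_1(m_1)^{-1}$.

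Let $\sigma_1$ and $\sigma_2$ be the irreducible representations of $L_1$ and $L_2$ with highest weights $\varpi_i$ and $\varpi_{\ga i}$. Each $\sigma_a$ is the $r$-th exterior power of the relevant factor of $\psi_a$, twisted by a character $\chi_a$ of $L_a$. Comparing highest weights gives
\[
f_i=c_r(V)\,\chi_2(t_2)\chi_1(t_1)^{-1}=\tr\bigl(\sigma_2(m_2)\sigma_1(m_1^{-1})\bigr).
\]
This proves the second statement, since determinants are also characters of $L_a$.

Now $\sigma_2(m_2)$ is a diagonal block of the matrix of $g$ in the $G$-module of highest weight $\varpi_{\ga i}$. Since $g^{-1}\in U_1^-m_1^{-1}U_1^+$, the matrix $\sigma_1(m_1^{-1})$ is a diagonal block of $g^{-1}$ in the $G$-module of highest weight $\varpi_i$. Both are regular on $G$.
\end{proof}

\subsection{The extended cluster}
From now on, $\zb$ is the union of the lists $\zb$ of Corollary \ref{GLvol} over the factors of $\GG$, and $N:=\dim G$.

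\begin{proposition}
\label{primes}
For each $z\in\zb$, the function $z(V)$ is a prime element of $\CC[G]$ times a Laurent monomial in the corner minors. Let $\xb$ consist of these prime elements and the members of $\yb$. Then $\xb$ has $N$ members, inverting them in $\CC[G]$ gives their Laurent polynomial ring, and
\begin{equation}
\label{haar}
\nu\doteq\prod_{j\notin\Ga_1}\De^{(1)}_j\prod_{j\notin\Ga_2}\De_j^{(2)}\prod_{i\in\Ga_1}f_i\cdot\dlog\xb .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{product}, $G^\circ$ is the fiber product over $\TB$ of $Y$ and the big cell of $\GG$. So Lemma \ref{Ychart}(a) and Corollary \ref{GLvol} show that the functions $(\yb,\zb(V))$ identify their common nonvanishing locus in $G^\circ$ with $(\CC^*)^N$.

We claim that no two of these functions vanish on the same prime divisor $E\subset G^\circ$. Let bars denote quotients by the center of $\GG$. The map $(t_1,t_2)\mapsto\bar\tau$ is a surjective homomorphism onto $\overline\TB$. By Lemma \ref{Ychart}(a) and (c), the map $\bar\tau\colon Y\to\overline\TB$ is dominant and sends each prime divisor onto a set of codimension at most one.

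Either $E$ dominates $Y$, or it is the preimage of a prime divisor of $Y$. In both cases its image in $\NN_+\times\overline\TB\times\NN_-$ has codimension at most one. The members of $\zb$ are distinct homogeneous primes, so at most one of them vanishes on $E$. At most one member of $\yb$ does too.

Suppose that some $y\in\yb$ and some $z(V)$ both vanish on $E$. Then $E$ is the preimage of a divisor of $Y$, and the irreducible function $z$ vanishes on a divisor of the form $\NN_+\times D\times\NN_-$. This makes $z$ a function of $\tau$ alone, contrary to Corollary \ref{GLvol}. The claim follows.

The units of $\CC[G^\circ]$ are, up to constants, the Laurent monomials in the $2|\Pi|$ corner minors. The other $N-2|\Pi|$ coordinates are thus pairwise coprime nonunits of the factorial ring $\CC[G^\circ]$. Each prime factor of one of them is a unit on the torus, and hence a Laurent monomial in the coordinates up to a constant. This forces each of them to be prime in $\CC[G^\circ]$. All assertions except \eqref{haar} follow, and $\dlog\xb\doteq\dlog\yb\wedge\dlog\zb(V)$.

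In the coordinates \eqref{gauss1}, $\nu\doteq t_1^{-2\rho}\dlog t_1\wedge\bigwedge_k da_k\wedge db_k$. Lemmas \ref{Ychart}(b) and \ref{product} turn this into
\[
\nu\doteq t_1^{-\rho+2\rho_1}\,t_2^{w\rho}\,\dlog\yb\wedge dV_+\wedge dV_- .
\]
Apply Corollary \ref{GLvol} to each factor of $\GG$. The products $\prod_{i<j}\tau_i/\tau_j$ contribute $t_2^{2\rho_2}t_1^{-2\rho_1}$, and $w\rho+2\rho_2=\rho$. By \eqref{fi},
\[
\nu\doteq t_1^{-\rho}t_2^{\rho}\prod_{i\in\Ga_1}\bigl(f_i\,t_1^{\varpi_i}t_2^{-\varpi_{\ga i}}\bigr)\cdot\dlog\xb ,
\]
which is \eqref{haar}.
\end{proof}

\section{Poisson brackets of the prime coordinates}
\label{brackets}

\subsection{Brackets of minors}
For the standard bracket, the next statement is due to Kogan and Zelevinsky \cite{KZ}.

\begin{lemma}
\label{yy}
The tuple $\yb$ is log-canonical.
\end{lemma}

\begin{proof}
Let $f,f'\in\yb$. The gradients $\nabla f$ and $\nabla f'$ are orthogonal to $\Lie K_+\supseteq\ga(\n_+)$. Hence the terms of $R$ that involve $\ga$ or $\ga^*$ contribute nothing to $\la R\nabla f,\nabla f'\ra$. The same holds for $R'$, using $K_-$. The Cartan terms contribute a constant multiple of $ff'$. So, modulo $\CC ff'$,
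\[
\{f,f'\}\equiv\la(\nabla'f)_<,\nabla'f'\ra-\la(\nabla f)_>,\nabla f'\ra .
\]

After interchanging $f$ and $f'$ if necessary, we have $f=\De^i_{u,v}$ and $f'=\De^j_{u',v'}$, where $u,v$ are initial subwords of $u',v'$. The invariance of $f$ gives
\[
(\nabla f)_>\in\n_+\cap\Ad_{\dot u}\n_-\subseteq\Ad_{\dot u'}\n_- .
\]
The last algebra annihilates $f'$ on the left, so the second term is zero. The first term is zero by the same argument on the right.
\end{proof}

\subsection{Brackets with the monodromy}
On each factor of $\Lie\GG$, use the multiple of the trace form for which $\psi_1|_{\g_1}$ is an isometry. Homogeneity of a function on $\GG$ refers to the center of $\GG$ and to conjugation by $\TB$.

\begin{proposition}
\label{VV}
Let $\ph,\ph'$ be nonzero homogeneous rational functions on $\GG$, and put $f=\ph(V)$, $f'=\ph'(V)$.

{\rm(a)} The function $f$ is an $H$-eigenfunction, and $\{f,y\}\in\CC fy$ for all $y\in\yb$.

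{\rm(b)} Modulo $\CC ff'$, the bracket $\{f,f'\}$ is the negative of \eqref{dagger}, evaluated at $V$.

{\rm(c)} If $\ph$ is invariant under conjugation and under the center of $\GG$, then $f$ is an $H$-invariant Casimir.
\end{proposition}

\begin{proof}
Extend $V$ to pairs $(g_1,g_2)$ by computing $A$ and $B$ in \eqref{V} from $g_1$, and $M$ from $g_2$. Put $F:=\ph(V)$.

Left multiplication by $(n,\ga(n))$, $n\in N_+$, multiplies both $A$ and $M$ by $\psi_1(n)$ on the left. Left multiplication of $g_2$ by $U_2^-$ does not change $M$. So both preserve $V$, and the same is true of their counterparts on the right.

Let $s_1,s_2\in T$ satisfy $s_1^\alpha=s_2^{\ga\alpha}$ for $\alpha\in\Ga_1$. Then $\psi_2(s_2)\psi_1(s_1)^{-1}$ is central. Right multiplication by $(s_1,s_2)$ multiplies $V$ by this element. Left multiplication does the same and also conjugates $V$ by $\psi_1(s_1)$. By \eqref{l0}, $F$ is admissible, and $f$ is an $H$-eigenfunction. Part (a) now follows from Lemma \ref{ham}, since $y$ is invariant under $K_+\times K_-$ and is an eigenfunction of $T\times T$.

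(b) Write $\xi=\xi(\ph)$. Let $\eta\in\g_1$ and $\bar\eta:=\psi_1(\eta)$. Put
\[
\delta:=\psi_2(\zeta)-\psi_1(\zeta),\qquad \delta':=\psi_2(\zeta')-\psi_1(\zeta').
\]
These are defined because $\zeta\in\tf+\Lie K_+$ and $\zeta'\in\tf+\Lie K_-$. By Lemma \ref{ham}, their central components are $f$ times constant vectors. Moreover,
\begin{equation}
\label{pair}
\la\zeta,\eta-\ga\eta\ra=-\la\delta,\bar\eta\ra,\qquad
\la\zeta',\eta-\ga\eta\ra=-\la\delta',\bar\eta\ra .
\end{equation}

\emph{The left term.} Acting on the left, $(\eta,\ga\eta)$ multiplies $AB$ and $M$ by $\exp(s\bar\eta)$. It fixes $(AB)^{-1}M$, and to first order it multiplies $B$ on the left by $\exp(s(\Ad_A^{-1}\bar\eta)_\le)$. Since $V=B\cdot(AB)^{-1}M\cdot B^{-1}$, the derivative of $F$ is $\la\xi_\ge,\Ad_A^{-1}\bar\eta\ra$. By \eqref{zeta} and \eqref{pair},
\[
\Ad_A^{-1}\delta\equiv-\xi_\ge\quad\text{modulo the center.}
\]
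Now replace $g$ by $e^{s\zeta}g$. By \eqref{V}, to first order $V$ is multiplied on the left by $\exp(s\Ad_A^{-1}\delta)$ and then conjugated by $\exp(s\psi_1(\zeta_0))$. Since $\zeta_0=fh$ and $\ph'$ is homogeneous,
\[
\la\zeta,\nabla f'\ra\equiv-\la\xi_\ge,\nabla\ph'\ra\pmod{\CC ff'} .
\]

\emph{The right term.} Acting on the right, $(\eta,\ga\eta)$ fixes $M(AB)^{-1}$, and to first order it multiplies $A$ on the right by $\exp(s(\Ad_B\bar\eta)_>)$. Since $V=A^{-1}\cdot M(AB)^{-1}\cdot A$, the derivative of $F$ is $-\la\xi_<,\Ad_B\bar\eta\ra$. Hence
\[
\Ad_B\delta'\equiv\xi_<\quad\text{modulo the center.}
\]
Replacing $g$ by $ge^{s\zeta'}$ multiplies $V$ on the right by $\exp(s\Ad_B\delta')$, to first order. So
\[
\la\zeta',\nabla'f'\ra\equiv\la\xi_<,\nabla'\ph'\ra\pmod{\CC ff'} .
\]
Lemma \ref{ham} now gives (b).

(c) The computations above show that $\lf$, $\lf'$ and $H$ move $V$ only by conjugations and central factors. So $f$ is $H$-invariant and $\zeta=\zeta'=0$.
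\end{proof}

Lemma \ref{yy}, Proposition \ref{VV} and Theorem \ref{GLn}(b) give the following.

\begin{corollary}
\label{logcan}
The tuple $\xb$ is log-canonical and consists of $H$-eigenfunctions.
\end{corollary}

\subsection{The inner corner minors}
The divisors of the inner corner minors lie outside $G^\circ$, so the product decomposition says nothing about them. We use their Hamiltonian vector fields instead.

Among the members of $\zb$, the $h_{ij}$ with $i<j$ and the $\ph_{k,n-k}$ are minors in the last columns. They do not depend on $V_-$, and there are $\dim K_-$ of them. Let $\xb^-$ consist of the corresponding members of $\xb$, together with $\yb$. It has $N-\dim K_-$ members. All of them are right $K_-$-invariant, by Lemma \ref{product}.

\begin{proposition}
\label{inner}
Let $\De$ be an inner corner minor. Then the other members of $\xb^-$ are algebraically dependent on $Z(\De)$.
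\end{proposition}

\begin{proof}
Let $\De=\De_i^{(a)}$ with $i\in\Ga_a$. The regular function $F(g_1,g_2):=\De(g_a)$ is admissible. By Lemma \ref{ham}, the Hamiltonian vector of $\De$ at a point $g\in Z(\De)$ is $\kappa g-g\kappa'$.

Suppose that $\kappa$ vanishes on $Z(\De)$. Apply \eqref{zeta} to $(\eta,\ga\eta)$, $\eta\in\g_1$. It shows that the left action of $\g_a$ preserves the ideal $(\De)$. As $\g_a$ is semisimple, $\De$ is then invariant under it. This is impossible, because the weight of $\De$, which is $-\varpi_i$ or $w\varpi_i$, is not orthogonal to $\Ga_a$.

So $\kappa\ne0$ at a general point $g\in Z(\De)$. No other corner minor vanishes there, so one of the decompositions \eqref{gauss1}, \eqref{gauss2} exists. Either one shows that $K_+\times K_-$ acts freely at $g$. Hence the Hamiltonian vector is not tangent to $gK_-$.

This vector and the tangent space of $gK_-$ thus span a subspace of $T_gZ(\De)$ of dimension $\dim K_-+1$. The differentials of all $x\in\xb^-$ annihilate this subspace, because $\{\De,x\}\in\CC\De x$. So the $N-\dim K_--1$ functions in question have rank at most $N-\dim K_--2$ on $Z(\De)$.
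\end{proof}

\begin{corollary}
\label{primechart}
Each $f_i$ is, up to a constant, a member of $\xb$. The tuple $\xb$ is a prime chart on $G$ whose frozen variables are the outer corner minors and the $f_i$.
\end{corollary}

\begin{proof}
Let $J$ be the regular function which multiplies $\dlog\xb$ in \eqref{haar}. The form $\bigwedge dx_i\doteq J^{-1}(\prod x_i)\,\nu$ is regular, so $J$ divides $\prod x_i$. If an inner corner minor divided $J$, the other variables would be algebraically independent on its zero set, by Lemma \ref{rank}. This would contradict Proposition \ref{inner}.

Since $J$ is squarefree, no corner minor divides any $f_i$. By Lemma \ref{fregular}, $f_i$ is therefore the prime element attached to $c_r(V)$ in Proposition \ref{primes}. The rest is Proposition \ref{primes} and Corollary \ref{logcan}.
\end{proof}

\section{The generalized cluster structure on $G$}
\label{mainsec}

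\subsection{Statement of the main result}
Call $k\in\ex$ \emph{special} if $x_k$ comes from the function $\ph_{11}$ on one of the factors of $\GG$.

\begin{theorem}
\label{main}
Let $G$ be a connected, simply connected, simple complex group and $\Ga$ a Belavin--Drinfeld triple. After rescaling its members, the prime chart $\xb$ is the extended cluster of a generalized seed $\Sigma$ with the following properties.

{\rm(a)} There are $2|\Pi\setminus\Ga_1|+|\Ga_1|$ frozen variables, namely the outer corner minors and the functions $f_i$, $i\in\Ga_1$.

{\rm(b)} The special index of a component of $\Ga_1$ of type $A_{n-1}$ has degree $n$. All other exchangeable indices have degree $1$.

{\rm(c)} All cluster variables are prime elements of $\CC[G]$, and $\CC[G]=\UU(\Sigma)$.

{\rm(d)} The bracket \eqref{bracket} is compatible for all choices of $R_0$ and $R_0'$.
\end{theorem}

\begin{example}
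\label{example}
Let $\Ga_1=\{\alpha_1\}$ and $\ga\alpha_1=\alpha_2$, with $G=Sp_6$ or $Spin_7$. There are $5$ frozen and $16$ exchangeable variables. Before rescaling, the special exchange polynomial is
\[
\De_2^{(1)}\bigl(\De_2^{(2)}\bigr)^2-f_1\,\De_1^{(1)}\De_2^{(2)}+\De_1^{(2)}\bigl(\De_3^{(2)}\bigr)^{e}\bigl(\De_1^{(1)}\bigr)^2,
\]
where $e=1$ for $Sp_6$ and $e=2$ for $Spin_7$. It is obtained from $\tau_2^2-c_1(V)\tau_2+c_2(V)$ by removing a Laurent monomial factor.
\end{example}

\subsection{The exchange polynomials}
Fix one bracket \eqref{bracket}, and let $\Omega$ be its form in the chart $\xb$. For $m\in\CC^N$, let $\chi(m)\in(\Lie H)^*$ be the corresponding linear combination of the $H$-weights of the $x_i$. Call a vector or a Laurent polynomial \emph{$f$-free} if it does not involve the variables $f_i$.

\begin{lemma}
\label{unique}
If $m\in\CC^N$ is $f$-free, $\chi(m)=0$ and $\Omega(m,-)=0$, then $m=0$.
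\end{lemma}

\begin{proof}
Let $W$ be the space of all $m$ with $\chi(m)=0$ and $\Omega(m,-)=0$. For $m\in W$, the form $\sum m_i\,dx_i/x_i$ annihilates the subspace of Lemma \ref{corank}. So $\dim W\le|\Ga_1|$.

By Proposition \ref{VV}(c), $W$ contains the exponent vectors of the $|\Ga_1|$ functions $c_r(V)^n/c_n(V)^r$. By Lemma \ref{fregular}, each of them is a power of its own $f_i$ times an $f$-free monomial. So these vectors form a basis of $W$, and no nonzero combination of them is $f$-free.
\end{proof}

For $k\in\ex$, let $P_k$ be a generator of $\pf_k$, chosen to be a polynomial that is not divisible by any variable. The ideal $\pf_k$ is $H$-stable. Together with Proposition \ref{local}(c), this shows that the difference $b$ of any two exponent vectors of $P_k$ solves the linear system
\begin{equation}
\label{system}
\chi(b)=0,\qquad\Omega(b,\ep_j)=0\quad(j\ne k).
\end{equation}

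\begin{proposition}
\label{shape}
{\rm(a)} If $k$ is not special, then $P_k$ is an $f$-free binomial.

{\rm(b)} If $k$ is special, then up to a constant and a Laurent monomial, $P_k$ equals $\sum_{r=0}^n\pm c_r(V)\,\ph_{21}(V)^r\ph_{12}(V)^{n-r}$.
\end{proposition}

\begin{proof}
(a) The ideal $\pf_k$ contains a nonzero $f$-free element. If $x_k$ is an inner corner minor, this is Proposition \ref{inner}. For the other exchangeable members of $\yb$, it is Lemma \ref{Ychart}(c). If $x_k$ comes from $z\in\zb$, take the exchange binomial of $z$ from Theorem \ref{GLn}(c), evaluated at $V$. It is divisible by $z(V)$ in $\CC[G^\circ]$. It is nonzero, being a sum of two Laurent monomials in the coordinates with coefficient $1$.

A divisor of an $f$-free element is $f$-free up to a monomial, so $P_k$ is $f$-free. By Lemma \ref{unique}, the functional $\Omega(-,\ep_k)$ is injective on the complex vector space of $f$-free solutions of \eqref{system}. This space therefore has dimension at most one. So $P_k$ is a Laurent monomial times a polynomial in a single Laurent monomial. Being irreducible over $\CC$, it has exactly two terms.

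(b) The displayed sum lies in $\pf_k$, by Theorem \ref{GLn}. Exactly one of its terms involves $f_{j_1}$, and it does so to the first power. So the sum is irreducible in $\TT_k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $d_k$ be as in part (b) of the theorem. Number the terms of $P_k$ by $s=0,\dots,d_k$, using the order of Proposition \ref{shape}(b) if $k$ is special. For $1\le s\le d_k$, let $b_{k,s}\in\ZZ^N$ be the exponent vector of the ratio of term $s$ to term $s-1$.

If $k$ is special, then $b_{k,s+1}-b_{k,s}$ is the exponent vector of $c_{s-1}c_{s+1}/c_s^2$, evaluated at $V$. This is a Casimir by Proposition \ref{VV}(c), and a Laurent monomial in the frozen variables by Lemma \ref{fregular}. So for all $k\in\ex$, the numbers
\[
\beta_{jk}:=(b_{k,s})_j\quad(j\in\ex),\qquad\lambda_k:=\Omega(b_{k,s},\ep_k)
\]
do not depend on $s$.

The vector $\sum_sb_{k,s}$ is $f$-free and nonzero. For special $k$ it is the exponent vector of $c_n(\ph_{21}/\ph_{12})^n$, evaluated at $V$, which is $\tau_1/\tau_2$ when $n=2$. By \eqref{system} and Lemma \ref{unique}, $\lambda_k\ne0$. By Proposition \ref{local}(c), $x_k$ is not Poisson-normal.

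\emph{Skew-symmetrizability.} Computing $\Omega(b_{k,1},b_{j,1})$ in two ways from \eqref{system} gives
\[
\lambda_k\beta_{kj}=-\lambda_j\beta_{jk}\qquad(j,k\in\ex).
\]
Join $j$ and $k$ by an edge if $\beta_{jk}\ne0$. On each connected component of this graph, the ratios $\lambda_j/\lambda_k$ are rational. Reversing the order of the terms of $P_k$ changes the signs of $\lambda_k$ and of column $k$ of $\beta$. So we can arrange that all these ratios are positive. Then $\beta$ is skew-symmetrizable.

\emph{Coefficients.} The vectors $b_{k,s}$ are linearly independent. Indeed, suppose that $\sum a_{k,s}b_{k,s}=0$. Applying $\Omega(-,\ep_k)$ gives $\sum_sa_{k,s}=0$ for each $k$. For special $k$, the entries at the variables $f_i$ give $a_{k,s}=a_{k,s+1}$. So all $a_{k,s}$ vanish.

We can therefore rescale the $x_i$ so that the coefficients of each $P_k$ are equal to one another, and then normalize them to $1$. No variable divides $P_k$, so $P_k$ now has the form \eqref{Pk}. This defines a generalized seed $\Sigma$ satisfying (a) and (b).

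By Corollary \ref{primechart}, all hypotheses of Theorem \ref{criterion} hold. It gives (c), and compatibility with the chosen bracket. The chart $\xb$ and the ideals $\pf_k$ do not depend on $R_0$ and $R_0'$. For any other choice of them, $\xb$ is again log-canonical, and the argument above again gives $\lambda_k\ne0$. So Theorem \ref{criterion} applies to the same seed, which proves (d). \qed

\medskip
Undoing the translation by $\dot w_0$ gives the Main Theorem. Its Corollary follows because $w_0=-1$ in the types listed there.

\begin{remark}
\label{convention}
In \cite{GSV2,GSV6}, the first and last terms of an exchange polynomial are coprime. In an intermediate term, the exponent of a frozen variable is the integer part of the linear interpolation between these two terms, plus a nonnegative contribution from a fixed coefficient string.

Our seeds have this form, with the $f_i$ as the strings, under the following condition. For $a=1,2$, every component $C$ of $\Ga_a$ and every $j\notin\Ga_a$, the numbers $\la\alpha,\alpha_j^\vee\ra$ with $\alpha\in C$ all vanish, except possibly for one value $-1$ at an end of $C$.

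Indeed, by \eqref{fi} the second differences of the exponents of $\De^{(a)}_j$ in the special exchange polynomial of $C$ are the numbers $-\la\alpha,\alpha_j^\vee\ra$. Mutation preserves these second differences up to reversing their order. Under the condition, an integer sequence with these second differences is the integer part of its linear interpolation, so its minimum is attained at an end.

The condition holds for all triples in types $A$ and $C$. It fails for $Spin_7$ in Example \ref{example}. In such cases the first and last terms may acquire a common frozen factor under mutation, as they may in the almost-cluster structures of \cite{GSV6,GSV7}.
\end{remark}

\end{document}
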